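# A PTAS for Uniform Capacitated k-Median in Doubling Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(1+\varepsilon)$-approximation for $k$-median with uniform hard capacities in every metric of fixed doubling dimension, in particular in $\mathbb R^d$ for every fixed $d$. It runs in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$ and violates neither the capacities nor the number of centers. A polynomial-time approximation scheme (PTAS) was previously known in the plane. Already in $\mathbb R^3$, no polynomial-time constant-factor approximation was known.

## 1. Introduction

An instance of *uniform capacitated $k$-median* consists of a finite metric $(X,d)$, clients $P$ and facilities $F$ located at points of $X$, and integers $k,U$. Several clients or facilities may share a point. We must open at most $k$ facilities, each at most once, and assign every client to an open facility, with at most $U$ clients per facility. The goal is to minimize the total assignment distance. Let $n=|P|+|F|$.

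### Previous results

- The best polynomial-time ratio in general metrics is a folklore $O(\log k)$, obtained from tree embeddings (see [4]). Constant ratios are known if $(1+\varepsilon)k$ facilities may be opened [13].
- Arora, Raghavan and Rao [1] gave a quasi-polynomial scheme in the plane that exceeds the capacities by a factor $1+\varepsilon$.
- Cohen-Addad [4] gave schemes without violations. They run in time $n^{(\log n/\varepsilon)^{O(D)}}$ in doubling dimension $D$, and in time $n^{\mathrm{poly}(1/\varepsilon)}$ in $\mathbb R^2$.
- In October 2026, Cheng, Mo and Ding [3] gave polynomial-time algorithms for fixed doubling dimension that open $(1+\varepsilon)k$ facilities. Their ratios are essentially $3-2\varepsilon$ for soft capacities and $1+2e^{-\varepsilon}$ for hard capacities. They record that a polynomial-time scheme with $k$ centers is known only in the plane.
- There are also Euclidean schemes whose running time is exponential in $k$ [8].

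### New result

**Theorem 1.** *Fix $D$. Given $\varepsilon>0$ and an instance of doubling dimension at most $D$, a randomized algorithm finds, with high probability, a feasible solution of cost at most $(1+\varepsilon)\mathrm{OPT}$ in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$. The polynomial and the exponent of $n$ depend only on $D$.*

Even in the plane this improves on [4], because the exponent of $n$ does not depend on $\varepsilon$.

Soft capacities are covered by making $k$ copies of each facility. Centers placed freely in $\mathbb R^d$ are also covered: guess the largest optimal cluster diameter $\Delta$, and use $k$ copies of each point of a grid of spacing $\varepsilon\Delta/n$ that lies within $2\Delta$ of a client. We do not treat non-uniform capacities or squared distances.

### Approach and credit

Our starting point is the budget analysis for uncapacitated clustering of Cohen-Addad, Karthik C. S., Saulpic and Schwiegelshohn [6], which refines [5]. They analyze a random decomposition against two solutions at once, a known solution $A$ and the unknown optimum. Each client has a budget that depends on its distances to both. A total allowance of $O(\varepsilon)(\mathrm{cost}(A)+\mathrm{OPT})$ pays for portal detours. It also pays for deleting a few optimal centers, which makes room for centers damaged by the cuts.

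In [6], a client hit by a bad cut is sent to another nearby center. Capacities forbid this, so we spend the budget differently. We view the difference between the two solutions as a flow, in which each client contributes a path whose length is the sum of its two distances. We cut this flow into moves that each change a *thin*, nearly one-dimensional, set of facilities. A random sphere passes near few points of a thin set. Hence $O(\log n/\log\log n)$ portals suffice to find an improving thin move, and local search does the rest.

We also use the following known ideas:

- local search for low-dimensional clustering [7, 10] and repeated improvement of a reference solution [4];
- random ball decompositions [14] and dissections adapted to the unknown solution [12];
- removing a smallest dense ball, and enumerating random radii inside a dynamic program [2];
- ball separators [11] and recursive division [9].

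## 2. The algorithm

### Conventions

Let $D\ge1$ be an integer and let $\varepsilon$ be a sufficiently small power of $1/2$. We prove a ratio of $1+O(\varepsilon)$. The notation $O(\cdot)$ hides constants depending only on $D$, and $O_\varepsilon(\cdot)$ also hides factors $\mathrm{poly}(1/\varepsilon)$. Balls $B(x,r)$ are closed.

We use only the packing property of doubling metrics: an $r$-separated subset of a ball of radius $R\ge r$ has $O((R/r)^D)$ points. In particular, for $h\ge1$, such a ball can be partitioned into $O(h^D)$ parts of diameter at most $R/h$.

We first bound the aspect ratio. Guess the longest assignment distance $\Delta$ in an optimum, and join points at distance at most $\Delta$. The optimum assigns clients within the resulting components, each of which has diameter at most $n\Delta$. Snapping each component to an $(\varepsilon\Delta/n)$-net changes costs by at most $2\varepsilon\,\mathrm{OPT}$ in total. We solve each component for every number of facilities and combine the answers by a knapsack dynamic program.

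After scaling, we may thus assume that all nonzero distances lie in $[1,2^L]$ and that $n\le 2^L$, where
$$L=O(\log n)+\mathrm{poly}(1/\varepsilon).$$
We take $L$ to be a power of two exceeding a sufficiently large polynomial in $1/\varepsilon$. No hidden constant depends on $L$. We also assume $k\le|F|$, $U\le n$ and $1\le |P|\le kU$.

**Weights.** Every client, and every edge, slot and arc introduced below, has *weight* $1/U$. Costs and total lengths are weighted sums. A facility therefore has capacity $1$.

**Thin sets.** Put $q=L^{1-1/(2D+2)}$. A set $Z$ is *$Q$-thin* if, for all $0<r\le R$, every $r$-separated subset of $Z$ lying in a ball of radius $R$ has at most $Q(L+qR/r)$ points.

### Patches

Fix a set $A$ of $k$ facilities and an optimal assignment $\alpha$ to $A$, of cost $C>0$. Let $\mathrm{load}(x)$ be the weight that $\alpha$ assigns to facilities at the point $x$. Let $\mathrm{cap}_S(x)$ be the number of facilities of $S$ at $x$.

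A *patch* $g$ is a multiset of directed edges on $X$, of two kinds:

- *ordinary edges* $x\to y$, of price $d(x,y)$;
- *refunds* $\alpha(p)\to p$, of price $-d(p,\alpha(p))$, at most one per client $p$.

Write $\mathrm{val}(g)$ for its total price and $|g|$ for its total length. Write $\partial g(x)$ for the weight entering $x$ minus the weight leaving $x$. The patch *serves* $S$ if $\mathrm{load}+\partial g\le\mathrm{cap}_S$ at every point.

**Lemma 2.** *If $g$ serves $S$, then $\mathrm{cost}(S)\le C+\mathrm{val}(g)$. Moreover, $S$ is served by a patch with at most $2n$ edges and no larger value or length.*

*Proof.* Put a token for client $p$ at $p$ if $p$ is refunded, and at $\alpha(p)$ otherwise. If the tokens at a point exceed its capacity, the serving inequality provides an outgoing ordinary edge. Move a token along it and delete the edge. This preserves the inequality, so eventually all tokens fit. The triangle inequality gives the cost bound. For the second claim, replace each token's trajectory by one edge. ∎

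Theorem 1 follows from two results.

**Theorem 3 (decomposition).** *There is $Q=O_\varepsilon(1)$ such that, for every $A$, there are at most $2n^2$ pairs $(S_i,g_i)$ with the following properties. Each $g_i$ serves $S_i$, each $S_i$ has at most $k$ facilities, each $S_i\triangle A$ is $Q$-thin, and*
$$\sum_i\mathrm{val}(g_i)\le \mathrm{OPT}-C+O(\varepsilon)C,\qquad \sum_i|g_i|=O(C).$$

**Theorem 4 (search).** *Given $A$, a randomized algorithm returns in time $2^{O(L)}$ a set $S'$ of at most $k$ facilities with the following guarantee. Fix any $S$ with $|S|\le k$ such that $S\triangle A$ is $Q$-thin, and any patch $g$ serving $S$. With probability at least $1/2$,*
$$\mathrm{cost}(S')\le C+\mathrm{val}(g)+O(\varepsilon)|g|.$$

*Proof of Theorem 1.* Start from any $k$ facilities. Repeatedly run the search, pad its output to $k$ facilities, and keep the result if it is cheaper. Stop if the cost reaches zero.

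Suppose $C>(1+c\varepsilon)\mathrm{OPT}$ for a large constant $c$. By averaging, some pair in Theorem 3 has $\mathrm{val}(g_i)+O(\varepsilon)|g_i|\le-\varepsilon C/(2n^2)$. So an iteration multiplies the cost by at most $1-\varepsilon/(2n^2)$ with probability at least $1/2$. Nonzero costs lie in $[1/U,\,n2^L/U]$. Hence $O(n^2L/\varepsilon)$ iterations suffice with high probability. The total time is $2^{O(L)}$. ∎

Sections 3 and 4 prove Theorem 3, and their constructions are used only in the analysis. Section 5 proves Theorem 4.

## 3. The difference between two solutions

### 3.1 Deleting some optimal facilities

For a solution with a given assignment, let $\sigma(H)$ be the unused capacity of its open facilities in $H\subseteq X$. Put $\psi_v(r)=\max\{0,\,1-\sigma(B(v,r))\}$.

**Lemma 5.** *For some integer $t\ge0$ there is a set $A^*$ of $k-t$ facilities, with an assignment $\omega$ of cost at most $\mathrm{OPT}+\varepsilon C$, such that*
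$$\int_0^\infty\psi_v(r)\,dr\ \ge\ \lambda:=\frac{\varepsilon C}{t+1}\qquad\text{for all }v\in A^*.\tag{1}$$

*Proof.* Start from an optimum with exactly $k$ facilities. If we close $v$ and move its clients to the nearest unused capacity, the weight that moves farther than $r$ from $v$ is $\psi_v(r)$. So the cost rises by at most $h(v)=\int\psi_v$, which is infinite if $v$ cannot be closed.

Repeatedly close a facility of minimum $h$. Unused capacity only decreases, so the successive minima satisfy $h_1\le h_2\le\cdots$. Stop after $t$ closings, where $t$ is the first index with $h_1+\dots+h_{t+1}>\varepsilon C$. Then $h_{t+1}>\lambda$. ∎

From now on $\sigma$ and $\psi_v$ refer to $(A^*,\omega)$. Facilities in $A\setminus A^*$ are *old*, and those in $A^*\setminus A$ are *new*.

### 3.2 Slots, arcs and systems

We place *slots* of two types, tails and heads, at the locations of facilities.

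- Each old facility *owns* $U$ tails, and each new facility *owns* $U$ heads.
- Each unused client place in $(A,\alpha)$ gives a *free head*.
- Each unused client place in $(A^*,\omega)$ gives a *free tail*.

Free slots have no owner. The free tails in $H$ have weight $\sigma(H)$.

An *arc* joins a tail to a head. It carries a patch that forms a walk, possibly empty, from the tail's location to the head's location. Its *length* is the distance between its ends. A *system* is a set of arcs that uses each slot and each refund at most once. For a set $E$ of arcs, $\|E\|$ is their total length.

**The initial system.** Draw an edge $\alpha(p)\to\omega(p)$ for each client. At every facility, out-degree minus in-degree equals the number of tails minus the number of heads. So the edges decompose into closed walks and tail-to-head walks, with each slot used once. Replace the edge of client $p$ by its refund followed by the ordinary edge $p\to\omega(p)$.

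A closed walk preserves all loads, so it has nonnegative value by the optimality of $\alpha$. Discard the closed walks. The other walks form a system $I_0$ whose combined patch $g_0$ satisfies
$$\mathrm{val}(g_0)\le \mathrm{OPT}-C+\varepsilon C,\qquad W:=\|I_0\|\le|g_0|\le3C.\tag{2}$$

**The move of a system.** An old or new facility is *whole* in a system $I$ if $I$ uses all its own slots. It is *broken* in $I$ if $I$ uses some but not all of them. Let $Z(I)$ be the set of whole and broken facilities, and let $\mathrm{br}(I)$ be the number of broken ones. Define the *defect*
$$\mathrm{def}(I)=\mathrm{br}(I)+(\text{weight of the free slots of }I).$$

Obtain $S(I)$ from $A$ by closing the whole old facilities and opening the whole or broken new ones. Then $S(I)\triangle A\subseteq Z(I)$.

The combined patch of $I$ serves $S(I)$. Indeed, at a facility of $A$, its load plus its free heads weigh at most $1$, and a closed facility emits weight $1$. A new facility receives weight at most $1$, and only if it is opened.

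Let $\mathrm{exc}(I)=|S(I)|-k$. Let $e(I)$ be the weight of the owned heads of $I$ minus that of its owned tails. This also equals the weight of its free tails minus that of its free heads. Hence
$$e(I)\le\mathrm{exc}(I)\le e(I)+\mathrm{br}(I),\qquad|\mathrm{exc}(I)|\le\mathrm{def}(I),\qquad e(I_0)=-t.\tag{3}$$

### 3.3 Splitting a system

A *split with payment $\pi$* replaces $I$ by systems $I',I''$ such that:

- their slots partition the slots of $I$;
- their patches together consist of the edges of $I$ and new ordinary edges of total length $\pi$;
- $\|I'\|+\|I''\|\le\|I\|+\pi$.

**Lemma 6 (exchange).** *Let $E\subseteq I$, and let $T$ be a set of $|E|$ tails and $|E|$ heads of $I$. Pair the slots used by $E$ but not in $T$ with the slots in $T$ not used by $E$, respecting types. Let $J$ be the weighted total distance of the pairs. Then there is a split with payment $2J$ in which $I'$ has slot set $T$ and $\|I''\|\le\|I\|-\|E\|+J$.*

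*Proof.* For each pair, swap the two arc ends, extending each of the two walks by one ordinary edge. Let $I'$ consist of the modified arcs of $E$. ∎

For a set $T$ of slots, $\mathrm{cut}(T)$ is the weight of the arcs with exactly one end in $T$. In this notation, a set of points stands for all slots located there, and a set of facilities stands for the slots they own.

A set $Y$ of whole facilities is *balanced* if it has equally many old and new members. In that case $\mathrm{match}(Y)$ is the minimum length of a perfect matching between them, where each pair has weight $1$.

**Lemma 7 (bypass).** *Let $T$ consist of the own slots of a balanced set $Y$ and possibly some free slots of $I$. There is a split with payment at most $2\,\mathrm{cut}(T)\,\mathrm{match}(Y)$ in which the slots of $I'$ are those of $T$, except for free slots of weight at most $\mathrm{cut}(T)$. For every slot set disjoint from $T$, its cut in $I''$ is at most its cut in $I$.*

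*Proof.* Form a digraph from the arcs with an end in $T$. Each pair of the optimal matching is one node, and every other slot is a node by itself. Pair nodes have equal in- and out-degree. Decompose the digraph into cycles and simple paths between single-slot nodes.

The paths with an end outside $T$ have weight at most $\mathrm{cut}(T)$. Turn each of them into one arc of $I''$. To do so, whenever it passes a pair with old member $a$ and new member $o$, insert an ordinary edge $o\to a$. This vacates one slot of $o$ and one of $a$. Join these two slots by a new arc $a\to o$ in $I'$, carrying one ordinary edge.

All remaining arcs inside $T$ go to $I'$. Arcs with no end in $T$ go to $I''$ unchanged, which gives the last claim. Each path visits each pair at most once, which gives the payment bound. ∎

**Lemma 8.** *Let $Y$ be balanced, and let $w(Y)$ be the total length of the arcs between its own slots. Let $\beta$ be the weight of the arcs entering its own slots from other slots. If $\beta<1$, then*
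$$\mathrm{match}(Y)\le \frac{w(Y)}{1-\beta}\qquad\text{and}\qquad\mathrm{match}(Y)\le w(Y)+\mathrm{diam}(Y).$$

*Proof.* By Kantorovich duality there is a $1$-Lipschitz function $\varphi$ with $\mathrm{match}(Y)=\int j(s)\,ds$. Here $j(s)$ is the number of new members of $Y$ in $\{\varphi>s\}$ minus the number of old ones.

Let $f(s)$ be the weight of the arcs within $Y$ that enter $\{\varphi>s\}$. Then $\int f\le w(Y)$ and $f\ge j-\beta$. As $j$ is an integer, $f\ge(1-\beta)j$, which gives the first bound. Also $j\le f+1$, and $j$ vanishes outside an interval of length $\mathrm{diam}(Y)$. This gives the second. ∎

## 4. Proof of the decomposition theorem

We split $I_0$ in three phases, each with total payment $O(\varepsilon)C$. The first two reduce all defects to $O_\varepsilon(1)$ while creating at most $t$ broken facilities. The third makes every system thin.

### 4.1 Phase 1: isolating most of the unused capacity

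**Lemma 9.** *With total payment $O(\varepsilon)W$, we can split $I_0$ into systems of defect less than $2$ and one further system $I^*$ of defect $O((t+1)/\varepsilon^3)$. No facility is broken.*

*Proof.* If $\sigma(X)<1$, then $\mathrm{def}(I_0)<t+2$ and we take $I^*=I_0$. So assume $\sigma(X)\ge1$. All cuts and all values $w(\cdot)$ below are measured in $I_0$.

**Regions.** Among the $v\in A^*$ with $\sigma(B(v,\varepsilon\lambda))>1/2$, choose a maximal set with pairwise distances greater than $2\varepsilon\lambda$. Call its members *anchors*. For an anchor $v$, let $r_v$ be the least radius with $\sigma(B(v,r_v))\ge1$. By (1), $r_v\ge\lambda$.

For distinct anchors $v,v'$, the two balls of radius $\varepsilon\lambda$ are disjoint and together have $\sigma>1$. Thus $r_v\le d(v,v')+\varepsilon\lambda$, so $d(v,v')\ge(1-\varepsilon)r_v$. The balls $B(v,r_v/3)$ are therefore disjoint. Put
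$$c_v=\int_0^{r_v/3}\mathrm{cut}(B(v,r))\,dr.$$
An arc contributes at most its length to each of at most two anchors, so $\sum_v c_v\le2W$.

Choose a radius in $[r_v/6,r_v/3]$ whose ball around $v$ has cut at most $6c_v/r_v$. This ball is the *region of $v$*. It has $\sigma<1$.

Partition the remaining points into *plain regions* of diameter at most $\varepsilon\lambda$, separating arcs of total weight $O(W/(\varepsilon\lambda))$. To see that this is possible, give each point of an $(\varepsilon\lambda/4)$-net a uniform radius in $[\varepsilon\lambda/4,\varepsilon\lambda/2]$, and assign each point to the first ball containing it. An arc of length $\ell$ is then separated with probability $O(\ell/(\varepsilon\lambda))$.

A plain region has $\sigma\le1/2$. Otherwise it would contain a candidate for an anchor. Every candidate is within $2\varepsilon\lambda$ of an anchor, and so lies in that anchor's region.

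Over all regions, $\sum_H\mathrm{cut}(H)=O(W/(\varepsilon\lambda))$. Call a region $H$ *exceptional* if $\mathrm{cut}(H)>\varepsilon$, or if it belongs to an anchor with $c_v>\varepsilon^2\lambda$. The number of exceptional regions is
$$O\big(W/(\varepsilon^2\lambda)\big)=O\big((t+1)/\varepsilon^3\big).$$

For any $H\subseteq X$, let $Y_H$ be the set of old and new facilities in $H$. Let $j(H)$ be the number of new ones minus the number of old ones. The weight entering the own slots of $Y_H$ from other slots is at most $\sigma(H)+\mathrm{cut}(H)$. In particular,
$$j(H)\le\sigma(H)+\mathrm{cut}(H).\tag{4}$$

**Claim.** *A non-exceptional region $H$ has $j(H)\le0$. If $j(H)=0$, then*
$$\mathrm{cut}(H)\,\mathrm{match}(Y_H)\le4\varepsilon\,w(Y_H)+24\varepsilon c_v,$$
*where the last term is present only if $H$ is the region of an anchor $v$.*

For a plain region, $\sigma(H)+\mathrm{cut}(H)\le3/4$. The claim follows from (4) and Lemma 8.

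Now let $H$ be the region of $v$. The function $\psi_v$ is nonincreasing, is at most $1$, and vanishes from $r_v$ on. So (1) gives
$$\int_{\varepsilon\lambda}^{2\varepsilon r_v}\psi_v(r)\,dr\ \ge\ 2\varepsilon\lambda-\varepsilon\lambda\ >\ 4c_v.$$
Hence some $r\in[\varepsilon\lambda,2\varepsilon r_v]$ has $\mathrm{cut}(B(v,r))<\psi_v(r)/4<1/8$. Put $H_1=B(v,r)$ and $H_2=H\setminus H_1$. Then
$$\sigma(H_1)+\mathrm{cut}(H_1)<1,\qquad\sigma(H_2)+\mathrm{cut}(H_2)\le\tfrac12+\tfrac18+\varepsilon\le\tfrac34.$$
By (4), both $j(H_1)$ and $j(H_2)$ are at most $0$. If $j(H)=0$, both parts are balanced. Apply the second bound of Lemma 8 to $H_1$ and the first to $H_2$. This gives $\mathrm{match}(Y_H)\le4w(Y_H)+4\varepsilon r_v$. The claim follows because $\mathrm{cut}(H)\le\min\{\varepsilon,6c_v/r_v\}$.

**Splitting.** Apply Lemma 7 in turn to the slots of each non-exceptional region with $j(H)=0$. Cuts of later regions do not increase, so the total payment is $O(\varepsilon)W$. Each system split off has free tails of weight less than $1$ and, being balanced, equally many free heads. Its defect is less than $2$.

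Let $I^*$ be the remainder. Since $\sum_Hj(H)=-t$, the claim and (4) show that the number of regions with $j(H)<0$ is at most
$$t+\sum_{H\text{ exceptional}}(1+\mathrm{cut}(H))=O\big((t+1)/\varepsilon^3\big).$$
Each exceptional or negative region leaves free tails of weight less than $1$ in $I^*$. Every other region $H$ leaves weight at most $\mathrm{cut}(H)$. Finally, the free heads of $I^*$ outweigh its free tails by exactly $t$. This proves the bound on $\mathrm{def}(I^*)$. ∎

### 4.2 Phase 2: bounded defect

**Lemma 10.** *There is a constant $b>0$ such that every system $I$ of sufficiently large defect $m$ has a split with payment at most $18\,m^{-1/(2D)}\|I\|$ whose two defects satisfy*
$$m',m''\in[\,bm/2,\ (1-b/2)m\,],\qquad m\le m'+m''\le m+O(\sqrt m).$$
*The total number of broken facilities increases by $O(\sqrt m)$.*

*Proof.* Spread the defect over the slots as *mass*. A free slot has mass $1/U$. Each broken facility divides mass $1$ equally among its slots in $I$. Other slots have mass $0$. The mass of an arc is the sum over its two ends, and is at most $2$.

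Let $R$ be the least radius such that the arcs contained in some ball $B(x,R)$ have mass at least $bm$.

Suppose $R>0$. Choose $\rho\in[R,2R]$ such that $B=B(x,\rho)$ has cut at most $\|I\|/R$. Each arc in $B$ of length at most $R/4$ is contained in one of $O(1)$ balls of radius $R/2$. These arcs therefore have mass $O(b)m$, which is at most $m/2$ for small $b$. Put them in a set $E$, and add further arcs contained in $B$ until the mass is at least $bm$. The slots in $B$ not used by $E$ belong to crossing arcs or to arcs longer than $R/4$. So they have weight at most $9\|I\|/R$.

If $R=0$, take $B=\{x\}$ and add arcs contained in $B$ to an initially empty $E$ in the same way. In both cases $E$ has mass in $[bm,m/2]$.

Partition $B$ into $O(\sqrt m)$ parts of diameter at most $Rm^{-1/(2D)}$. For each part and slot type, list the slots by nondecreasing mass, keeping the own slots of each facility consecutive. Suppose $E$ uses $s$ slots of this list, and slide a window of $s$ slots along it. The first window has at most the mass of the slots used by $E$, and the last has at least that mass. Each step changes the mass by at most $1$. So some window matches that mass to within $1$.

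Let $T$ be the union of these windows. Apply Lemma 6, pairing slots within parts. Then $J\le9m^{-1/(2D)}\|I\|$. Each window divides at most two facilities, and all other facilities keep their contribution to the defect. Thus $m'$ is the mass of $E$ up to $O(\sqrt m)$, and all the claims follow. ∎

Starting from $I^*$, apply Lemma 10 recursively while the defect exceeds a large integer $K$.

The defect decreases geometrically along each branch. Hence the product of the factors $1+18m^{-1/(2D)}$ along any branch is $1+O(K^{-1/(2D)})$. By induction, the length of a system plus all payments below it is at most its length times the largest such product. So the total payment is $O(K^{-1/(2D)})\|I^*\|$.

Put $K'=bK/2$. We claim that, starting from defect $m\ge K'$, the recursion increases the number of broken facilities by at most $c\,(m/\sqrt{K'}-\sqrt m)$, for a constant $c$. This is clear for $m\le K$. Otherwise $\sqrt{m'}+\sqrt{m''}\ge\sqrt{(1+b)m}$, so by induction the increase is at most
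$$O(\sqrt m)+c\left(\frac{m+O(\sqrt m)}{\sqrt{K'}}-\sqrt{(1+b)m}\right).$$
This gives the claim if first $c$ and then $K$ is chosen large enough.

The total number of broken facilities is therefore $O((t+1)\varepsilon^{-3}K^{-1/2})$. Choose $K=O_\varepsilon(1)$ so that this number is less than $t+1$ and the payment is $O(\varepsilon)C$. By integrality, the systems from Phases 1 and 2 satisfy
$$\mathrm{def}(I)\le K\ \text{ for every }I,\qquad\sum_I\mathrm{br}(I)\le t.\tag{5}$$

### 4.3 Phase 3: thin systems

In this subsection, "thin" means $O_\varepsilon(1)$-thin.

**Lemma 11.** *Let $\mathrm{def}(I)\le K$. Either $Z(I)$ is thin, or there is a split in which the slots of $I'$ are exactly the own slots of a nonempty thin set of whole facilities, and the payment is at most $4\varepsilon(\|I\|-\|I''\|)$.*

*Proof.* Any application of Lemma 6 with $J\le\varepsilon\|E\|$ meets this payment bound. Call an arc *inner* if both its slots are owned by whole facilities.

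**Step 1: parallel arcs.** Suppose that for some $\ell>0$ there is a set $E$ of $U$ inner arcs of length at least $\ell$, whose tails have diameter at most $\varepsilon\ell/2$ and whose heads have diameter at most $\varepsilon\ell/2$. Take the owner of one tail and the owner of one head, and let $T$ be their own slots. Lemma 6 applies with $J\le\varepsilon\ell\le\varepsilon\|E\|$, and we are done.

So assume there is no such set. By packing:

(a) The inner arcs with length in $(\ell,2\ell]$ and an end in a given ball of radius $100\ell$ have weight $O_\varepsilon(1)$.

There are $O(L)$ nonempty dyadic length classes. Summing (a) over them gives:

(b) The inner arcs longer than $R$ with an end in a given ball of radius $3R$ have weight $O_\varepsilon(L)$.

**Step 2: a well-connected set.** Let $Y$ be an inclusion-minimal nonempty set of whole facilities with $\mathrm{cut}(Y)<\varepsilon$. If there is none, let $Y$ be the set of all whole facilities. In both cases $\mathrm{cut}(Y)\le K$, and every nonempty proper subset of $Y$ has cut at least $\varepsilon$.

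Let $\mu(x,R)$ be the total length of the arcs within $Y$ that have length at most $R$ and an end in $B(x,R)$. Let $R_0$ be the least power of two such that $\mu(x_0,R_0)\ge qR_0$ for some $x_0$. If there is none, put $R_0=\infty$. Then
$$\mu(x,R)=O_\varepsilon(qR)\qquad\text{for all }x\text{ and all }R\le6R_0.\tag{6}$$
For $R\le R_0/2$, this follows from the minimality of $R_0$. For larger $R$, cover $B(x,R)$ by $O(1)$ balls of radius $R_0/2$, and use (a) for the arcs longer than $R_0/2$.

Let $Y_0=Y\cap B(x_0,3R_0)$, or $Y_0=Y$ if $R_0=\infty$. We show that $Y_0$ is thin.

Take $N\ge2$ points $z_1,\dots,z_N$ of $Y_0$ that are $r$-separated and lie in $B(x,R)$, where $r\le R$. We may assume $R\le3R_0$: otherwise either $r>3R_0$ and $N=O(1)$, or we can use the ball $B(x_0,3R_0)$ instead.

Choose $s$ uniformly in $(0,r/2)$. The sets $Y\cap B(z_i,s)$ are disjoint nonempty proper subsets of $Y$, so their cuts sum to at least $\varepsilon N$. We bound this sum from above.

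- Arcs with only one end in $Y$ contribute at most $K$.
- Arcs within $Y$ longer than $R$ contribute $O_\varepsilon(L)$, by (b).
- The other arcs contribute at most $4\mu(x,2R)/r$ in expectation. Indeed, each end of an arc of length $\ell$ is at distance less than $r/2$ from at most one $z_i$. The arc crosses the ball around that $z_i$ with probability at most $2\ell/r$.

By (6), $N=O_\varepsilon(L+qR/r)$, as required.

**Step 3: the case $R_0=\infty$.** Now $Y$ is thin. If no nonempty set of whole facilities has cut less than $\varepsilon$, then $Z(I)$ consists of $Y$ and at most $K$ broken facilities. So $Z(I)$ is thin.

Otherwise $\mathrm{cut}(Y)<\varepsilon<1$, which forces $Y$ to be balanced. Apply Lemma 7 to its own slots. Lemma 8, applied in $I'$ with $\beta=0$, gives $\mathrm{match}(Y)\le\|I'\|$. So the payment is at most $2\varepsilon\|I'\|$, while $\|I\|-\|I''\|\ge(1-2\varepsilon)\|I'\|$. This is the required split.

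**Step 4: the case $R_0<\infty$.** Let $Y_1=Y\cap B(x_0,\rho)$ with $\rho$ uniform in $[2R_0,3R_0]$. By (6), the arcs within $Y$ of length at most $R_0$ contribute $O_\varepsilon(q)$ to $\mathrm{cut}(Y_1)$ in expectation. Using also (b) and $\mathrm{cut}(Y)\le K$, fix $\rho$ with $\mathrm{cut}(Y_1)=O_\varepsilon(L)$.

The arcs within $Y_1$ have total length at least $\mu(x_0,R_0)\ge qR_0$. Omit fewer than $U$ of them to get a set $E$ whose size is divisible by $U$. Then $\|E\|\ge(q-6)R_0$.

Let $h=L^{1/(D+1)}$. Partition $Y_1$ into $O(h^D)$ parts of diameter at most $R_0/h$. If the tails of $E$ in a part have weight $y$, select $\lfloor y\rfloor$ or $\lceil y\rceil$ old facilities there, so that $|E|/U$ are selected in total. Select new facilities in the same way, using the heads. The selected set is thin because it lies in $Y_0$. Let $T$ be its own slots.

The slots of $T$ not used by $E$ have weight at most $\mathrm{cut}(Y_1)+2=O_\varepsilon(L)$. In Lemma 6, pair slots within parts as far as possible. For each part and type, weight less than $1$ is left over. Pair it arbitrarily, over distance at most $6R_0$. Then
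$$J=O_\varepsilon\big(LR_0/h+h^DR_0\big)=O_\varepsilon\big(L^{D/(D+1)}\big)R_0\le\varepsilon\|E\|.$$
The last inequality holds because $q=L^{D/(D+1)}\cdot L^{1/(2D+2)}$ and $L$ is large. ∎

Apply Lemma 11 repeatedly to each system from Phases 1 and 2, continuing with $I''$. Each split removes a facility, so the process ends. The payments telescope to $O(\varepsilon)C$. No further facility is broken, so (5) still holds. Every system $I$ now has $Z(I)$ thin.

### 4.4 Respecting the bound $k$

Discard empty systems. At most $2n^2$ systems remain, since there are at most $2Uk$ tails. By (3) and (5),
$$|\mathrm{exc}(I)|\le K\ \text{ for every }I,\qquad\sum_I\mathrm{exc}(I)\le-t+t=0.$$

Add dummy items of excess $1$ to make the sum zero. Partition all items into minimal nonempty zero-sum groups. Each group has at most $2K$ members. To see this for a group that is not a singleton, order it by taking a positive item when the partial sum is at most $0$, and a negative item otherwise. The nonempty partial sums lie in $(-K,K]$, and they are distinct by minimality.

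For each group, let $I_i$ be the union of its systems. Excess is subadditive under such unions, so $S_i=S(I_i)$ has at most $k$ facilities. The set $S_i\triangle A$ lies in a union of at most $2K$ thin sets, so it is $Q$-thin for some $Q=O_\varepsilon(1)$.

Let $g_i$ be the combined patch of $I_i$. It serves $S_i$. Together the $g_i$ consist of $g_0$ and new edges of total length $O(\varepsilon)C$. Now (2) proves Theorem 3. ∎

## 5. Proof of the search theorem

### 5.1 The dynamic program

For powers of two $r$, fix nested nets $N_{2r}\subseteq N_r$. Each $N_r$ is $r$-separated, and every point is within $r$ of it.

**The tree.** Each node is a nonempty set $H\subseteq X$ with a chosen point $x_H\in H$. The root is $X$. A singleton has *scale* $R_H=0$ and no children. Otherwise $R_H$ is the power of two with $8R_H\le\mathrm{diam}(H)<16R_H$.

Put $M=8D+8$. At each non-singleton node, draw $M+1$ independent uniform radii $\rho\in[R_H,2R_H]$. Each radius gives a pair of nonempty children, $H\cap B(x_H,\rho)$ and $H\setminus B(x_H,\rho)$.

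Scales do not increase along a branch, and the first child of a pair has scale at most $R_H/2$. So the nodes of a fixed scale $R$ on a branch have $R$-separated chosen points, and there are $O(1)$ of them. The tree therefore has depth $O(L)$ and size $2^{O(L)}$.

**States.** Let $\delta_x$ be the function with value $1/U$ at $x$ and $0$ elsewhere. A *state* of $H$ is a function
$$\xi=z_0\,\delta_{x_H}+a\sum_{i=1}^{s}z_i\,\delta_{y_i}.$$
Here $s\le L/\log L$, and the integer coefficients satisfy $|z_0|\le2n$, $1\le a\le2n$ and $|z_i|\le2L^5$. The points $y_i$ lie in $N_{\varepsilon R_H/L^2}\cap B(x_H,33R_HL^2)$, a set of size $L^{O(1)}$. For singletons we require $s=0$. Each node has $O(n^2)\,L^{O(L/\log L)}=2^{O(L)}$ states.

**The table.** An entry $V(H,\xi,i)$, when finite, is the value of a patch $g_H$ stored together with a set $S_H$ of $i$ facilities in $H$. The patch uses only refunds with both ends in $H$, and it satisfies
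$$\mathrm{load}|_H+\xi+\partial g_H\le\mathrm{cap}_{S_H}\quad\text{on }X.\tag{7}$$
Ordinary edges may go anywhere. The entry is the best of the following options.

1. *Stop.* Take $S_H=A\cap H$ if this set has size $i$. If $H$ is a singleton, any $i$ facilities there may be taken instead. Compute the cheapest allowed patch satisfying (7).
2. *Split.* Choose a pair of children $H_1,H_2$, states $\xi_1,\xi_2$ for them, and $i_1+i_2=i$. Take the two stored solutions and add the cheapest patch $g'$ with $\partial g'=\xi_1+\xi_2-\xi$ that uses only refunds with one end in each child.

Both patch computations are integral minimum-cost flow problems, in which each refund can be used once. Adding the children's inequalities gives (7) in the split option, and no refund is used twice. Filling the table takes time $2^{O(L)}$.

Return the set $S'$ stored in the best entry $V(X,0,i)$ with $i\le k$. By Lemma 2, $\mathrm{cost}(S')$ is at most $C$ plus that entry.

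Now fix $S$ and $g$ as in Theorem 4. By Lemma 2, we may assume $g$ has at most $2n$ edges. We exhibit a sequence of options that produces $S$, using the edges of $g$ and extra ordinary edges of expected total length $O(\varepsilon)|g|$. Markov's inequality then proves the theorem.

### 5.2 Choosing cuts and portals

Let $Z$ be the set of locations of $S\triangle A$. We select a binary subtree from the root down. Stop at $H$ if it is a singleton or is disjoint from $Z$. In both cases the stop option allows $S_H=S\cap H$.

Otherwise write $x=x_H$ and $R=R_H$. For a radius $\rho$ and a point $u\in H$, let $s(u)$ be the least power of two that is at least
$$\max\{\,d(u,Z),\ |d(u,x)-\rho|,\ R/L^2\,\}.$$
Since $H$ meets $Z$, we have $s(u)\le16R$. The *portal* $\pi(u)$ is the point of $N_{\varepsilon s(u)}$ nearest to $u$. Call $\rho$ *good* if there are at most $L/\log^3L$ distinct portals.

**Lemma 12.** *A uniform $\rho\in[R,2R]$ fails to be good with probability at most $L^{-1/(4D+4)}$.*

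*Proof.* There are $O(\log L)$ possible values of $s(u)$. Fix one, say $s$, and let $Z_s$ be a maximal $s$-separated subset of $Z\cap B(x,32R)$.

If $s(u)=s$, then $u$ is within $2s$ of some $z\in Z_s$ with $|d(z,x)-\rho|\le3s$. A given $z$ satisfies this inequality with probability at most $6s/R$, and it accounts for $O(\varepsilon^{-D})$ portals. We bound $|Z_s|$ both by packing and by thinness. The expected number of portals for this $s$ is then
$$O_\varepsilon\Big(\min\big\{(R/s)^{D-1},\ q+Ls/R\big\}\Big)=O_\varepsilon\big(q+L^{1-1/D}\big)=O_\varepsilon(q).$$
For the first equality, use the first term when $R/s\le L^{1/D}$ and the second term otherwise.

By Markov's inequality, the failure probability is $O_\varepsilon(q\log^4L/L)$. This is at most $L^{-1/(4D+4)}$ because $L$ is large. ∎

Select the first good radius among the first $M$ drawn at $H$. If none is good, which has probability at most $L^{-2}$, we *fall back*. In that case select the last radius, and let every $\pi(u)$ be the point of $N_R$ nearest to $x$. In both cases, continue in the two selected children. We always have $d(u,\pi(u))\le17R$.

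### 5.3 Choosing states

An edge of $g$ with both ends in one selected leaf is used in that leaf's patch. Every other edge $e$ is separated at a unique selected node $H_e$, and is used in that node's patch $g'$. Let $R_e$ be the scale of $H_e$, and let $\pi_e$ be its portal map.

Suppose a selected node $H$ contains exactly one end $u$ of $e$. Define the *position* of this end at $H$ to be
$$\pi_e(u)\ \text{ if }R_H\ge R_e/L^2,\qquad\quad x_H\ \text{ otherwise.}$$
Let $\xi'_H$ be the sum of $\pm\delta_{\text{position}}$ over all such ends, with sign $+$ when $e$ points to $u$. At the root, $\xi'_X=0$.

Apart from $x_H$, the support of $\xi'_H$ consists of portals of the $O(\log L)$ ancestors whose scale is at most $R_HL^2$. There are at most $L/\log L$ such portals, and they lie in the set allowed for the $y_i$.

Let $m_H\le2n$ be the number of edges with exactly one end in $H$, and put $a=\max\{1,\lfloor m_H/L^5\rfloor\}$. Round each integer coefficient away from $x_H$ toward zero to a multiple of $a$, and move the remainders to $x_H$. The result $\xi_H$ is a state.

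Each remainder is at most $m_H/L^5$ in absolute value. So the rounding is realized by ordinary edges of total length at most
$$\frac1U\cdot L\cdot\frac{m_H}{L^5}\cdot33R_HL^2=\frac{m_H}{U}\cdot O(R_H/L^2).\tag{8}$$

Now add extra ordinary edges as follows. For each end $u$ of a separated edge $e$:

- at the leaf containing $u$, connect $u$ to its position there;
- at each node strictly between that leaf and $H_e$, connect its position at the child to its position at the node;
- at $H_e$, connect its position at the child back to $u$.

Orient these edges as listed if $e$ leaves $u$, and in reverse if $e$ points to $u$. Then each split patch has $\partial g'=\xi'_{H_1}+\xi'_{H_2}-\xi'_H$. At each leaf, the left side of (7), with $\xi'_H$ in place of $\xi$, equals $(\mathrm{load}+\partial g)|_H$. This is at most $\mathrm{cap}_{S\cap H}$.

Finally, add the rounding edges of each node to its own patch and, in the opposite direction, to its parent's patch. This replaces every $\xi'_H$ by $\xi_H$. We have obtained a valid sequence of options.

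### 5.4 The expected extra length

Fix an edge $e$ of length $\ell$ and an end $u$. Charge to this end its connecting edges and its share of (8). We omit the common weight $1/U$.

There are $O(1)$ nodes of each scale on a branch. So the rounding shares, and the moves among the points $x_H$, form geometric sums. If $e$ is separated, the charge is therefore
$$O\big(d(u,\pi_e(u))+R_e/L^2\big).$$
If $e$ is separated by a good radius $\rho$, then $|d(u,x_{H_e})-\rho|\le\ell$, and the charge is
$$O\big(\varepsilon\ell+\varepsilon\,d(u,Z)+R_e/L^2\big).\tag{9}$$
After a fallback, the charge is $O(R_e)$.

Follow the chain of selected nodes containing both ends of $e$, and condition on reaching a non-leaf node of scale $R$. By a union bound over its radii, $e$ is separated there with probability at most $(M+1)\ell/R$. The last radius is independent of the first $M$, so $e$ is separated there by a fallback with probability at most $L^{-2}\ell/R$. The node meets $Z$, so $d(u,Z)\le16R$.

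We now sum over the $O(L)$ nodes of the chain.

- The first term of (9) is paid at most once and contributes $O(\varepsilon\ell)$.
- The second contributes $O(\varepsilon\ell)\sum_R d(u,Z)/R=O(\varepsilon\ell)$, where the sum runs over the scales $R\ge d(u,Z)/16$.
- The third term and the fallbacks contribute $O(\ell/L^2)$ per node, hence $O(\ell/L)=O(\varepsilon\ell)$ in total.

Summing over all edge ends gives expected extra length $O(\varepsilon)|g|$. This proves Theorem 4 and completes the proof of Theorem 1. ∎
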